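\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsfonts,amsmath,latexsym,times}

\title{Isotropic measures with few atoms and extremal properties of the cube and the cross-polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove in every dimension $n$ that the regular cross-polytope has the largest volume among polytopes with $2n$ vertices in a ball, and that its vertices give the thinnest covering of the sphere by $2n$ equal caps. The second statement was conjectured by B\"or\"oczky and Wintsche. Both are cases of inequalities for $n+k$ points that are sharp whenever $k$ divides $n$, and for $2n$ points we establish stability versions. We also determine the vertex index of the ball. For isotropic measures with $n+k$ equal atoms, we prove a sharp lower counterpart of the volume bound behind Ball's reverse isoperimetric inequality.
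\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Let $B^n$ be the unit ball of $\R^n$, $n\ge2$, and let $T^n$ be a regular simplex circumscribed about it. We write $V$, $S$, $R$ and $r$ for volume, surface area, circumradius and inradius. A measure $\mu$ on $S^{n-1}$ is isotropic if $\int u\otimes u\,d\mu=\Id$, and centred if $\int u\,d\mu=0$. Put
$$Z(\mu)=\{x\in\R^n:\langle x,u\rangle\le1\mbox{ for all }u\in{\rm supp}\,\mu\}.$$
The first inequality below yields the reverse isoperimetric inequality.

\medskip
\noindent{\bf Theorem A} (K.~Ball \cite{Ball91}, F.~Barthe \cite{Bar98}) {\it If $\mu$ is discrete, centred and isotropic, then}
$$V(Z(\mu))\le V(T^n)\qquad\mbox{and}\qquad V({\rm conv}\,{\rm supp}\,\mu)\ge V((T^n)^\circ).$$

Moreover $Z(\mu)\subset nB^n$, by John's argument. K.~J.~B\"or\"oczky and D.~Hug \cite{BH} proved a stability version of the first inequality.

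These results identify the polytopes furthest from the ball. We ask the opposite question: how close to the ball can a polytope be if its number of vertices or facets is prescribed? It belongs to L.~Fejes T\'oth's programme of characterizing regular polytopes by extremal properties \cite{FT}. The simplex is understood in all dimensions, and the octahedron and the cube in $\R^3$. For the cross-polytope and the cube in general dimension, the optimal orders of magnitude are known (see \cite{CP,Tik,BBN}), but to our knowledge the exact problems have remained open.

Throughout, $N=n+k$ with $k\ge1$, and polytopes have interior points. For $k\le n$, split $\R^n$ into $k$ orthogonal subspaces of dimensions $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$, and inscribe a regular simplex in the unit ball of each. Let $Q_{n,k}$ be the convex hull of these simplices. It has $N$ vertices, and $Q_{n,n}$ is the regular cross-polytope.

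\begin{theo}\label{vol}
If $Q\subset B^n$ is a polytope with at most $N$ vertices, then
$$V(Q)\le\frac1{n!}\left(\frac Nn\right)^{n/2}\left(\frac Nk\right)^{k/2}.$$
Equality holds if and only if $k$ divides $n$ and $Q$ is congruent to $Q_{n,k}$. In particular, the regular cross-polytope is the unique polytope of maximal volume with $2n$ vertices in $B^n$.
\end{theo}

When $k$ is small, divisibility is not needed to identify the maximizer.

\begin{theo}\label{few}
There is an absolute constant $c$ such that, for $n\ge ck^6$, every polytope of maximal volume with at most $N$ vertices in $B^n$ is congruent to $Q_{n,k}$.
\end{theo}

The closest earlier work is due to \'A.~G.~Horv\'ath and Z.~L\'angi \cite{HL}, who found the maximizers for $k=2$, and for $k=3$ when $n$ is odd. J.~Berman and K.~Hanes \cite{BeH} treated up to eight vertices in $\R^3$.

Our next result is an inequality of isoperimetric type.

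\begin{theo}\label{surf}
If $Q$ is a polytope with at most $N$ vertices, then
$$\frac{V(Q)}{S(Q)}\le\frac{\sqrt k}{n^2}\,R(Q).$$
Equality holds if and only if $k$ divides $n$ and $Q$ is similar to $Q_{n,k}$.
\end{theo}

\begin{coro}\label{radii}
\begin{description}
\item{\rm(i)} A polytope with at most $N$ vertices, or with at most $N$ facets, satisfies $R\ge(n/\sqrt k)\,r$. Equality holds if and only if $k$ divides $n$ and the polytope is similar to $Q_{n,k}$ or to $Q_{n,k}^\circ$, respectively.
\item{\rm(ii)} If $2n$ caps of radius $\alpha$ cover $S^{n-1}$, then $\cos\alpha\le1/\sqrt n$. Equality holds only if their centres are the vertices of a regular cross-polytope.
\item{\rm(iii)} The vertices $v_j$ of any polytope containing $B^n$ satisfy $\sum_j\|v_j\|\ge2n^{3/2}$. Equality holds only for regular cross-polytopes circumscribed about $B^n$.
\end{description}
\end{coro}

Part (ii) is the conjecture of B\"or\"oczky and G.~Wintsche \cite{BW}; see also \cite[p.~194]{Bor} and its restatement by G.~Ivanov and M.~Nasz\'odi \cite{IN}. It was known for $n\le4$ \cite{FT,DLMZ}, and for antipodal configurations it follows from the work of Ball and M.~Prodromou \cite{BP}. For $k\le n$, K.~Tikhomirov \cite{Tik} obtained the order $n/\sqrt k$ in (i), with an unspecified constant. Part (iii) says that the vertex index of $B^n$ is $2n^{3/2}$, as conjectured by K.~Bezdek and A.~Litvak \cite{BL}. Bounds of this order appear in \cite{BL,GL}.

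For measures with equal atoms we also obtain the lower counterpart of Ball's bound.

\begin{theo}\label{circ}
Let $\mu$ be a centred, isotropic measure with $N$ atoms of equal mass. Then
$$V(Z(\mu))\ge\left(\frac nk\right)^{n/2}\left(\frac Nk\right)^{N/2}\Gamma\left(\frac Nk\right)^{-k}.$$
Equality holds if and only if $k$ divides $n$ and $Z(\mu)$ is congruent to $Q_{n,k}^\circ$. For $N=2n$, this says that $V(Z(\mu))\ge2^n$, with equality only for cubes.
\end{theo}

By the theorems of Lindel\"of and C.~M.~Petty \cite{Pet}, a polytope with $2n$ facets that minimizes $S^n/V^{n-1}$ is similar to some $Z(\mu)$, with weights proportional to the facet areas. Theorem~\ref{circ} shows that the cube is the only possible minimizer whose facets have equal areas. We have not been able to remove this hypothesis, so the unrestricted isoperimetric problem for $2n$ facets is not settled here. Apart from Theorem~\ref{few}, we also leave open the exact extremizers when $k$ does not divide $n$.

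Finally, as in \cite{BH}, we strengthen the characterization of the extremal polytope to a stability estimate.

\begin{theo}\label{stab}
Let $Q\subset B^n$ be a polytope with at most $2n$ vertices, and let $\eps\in[0,1)$. Suppose that
$$V(Q)\ge(1-\eps)\,\frac{2^n}{n!}\qquad\mbox{or}\qquad\frac{V(Q)}{S(Q)}\ge(1-\eps)\,n^{-3/2}.$$
Then $Q$ is within Hausdorff distance $cn^3\sqrt\eps$ of a regular cross-polytope inscribed in $B^n$, where $c$ is an absolute constant.
\end{theo}

The second hypothesis holds if $r(Q)\ge(1-\eps)/\sqrt n$, so this includes a stability version of Corollary~\ref{radii}(ii). Turning one axis of the cross-polytope through a small angle $t$ changes both functionals by a quantity of order at most $t^2$. Hence the exponent $1/2$ is optimal under both hypotheses.

\section{Triangulations and linear relations}\label{secprelim}

The constants in $O(\cdot)$ are absolute. Let $H(t)=-t\log t-(1-t)\log(1-t)$ and
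$$\beta(n,k)=\left(\frac Nn\right)^{n/2}\left(\frac Nk\right)^{k/2}=\exp\left(\frac N2H\left(\frac kN\right)\right).$$
Then
\begin{equation}\label{mono}
\frac{\partial}{\partial k}\log\beta(n,k)=\frac12\log\frac Nk>0.
\end{equation}
If the simplices defining $Q_{n,k}$ have $N_1,\ldots,N_k$ vertices, then
\begin{equation}\label{model}
\log\bigl(n!\,V(Q_{n,k})\bigr)=\frac12\sum_{a=1}^k\phi(N_a),\qquad\phi(t)=tH(1/t),\qquad\phi''(t)=-\frac1{t(t-1)}.
\end{equation}
If $k$ divides $n$, then $Q_{n,k}^\circ$ is the product of $k$ copies of $T^{n/k}$, and all its vertices have norm $n/\sqrt k$. The ``if'' parts of the equality statements follow from these facts and $V(T^d)=d^{d/2}(d+1)^{(d+1)/2}/d!$.

Given a polytope $Q$ with vertices $v_1,\ldots,v_N$, fix a triangulation of its boundary without new vertices. Let $\T$ be the family of index sets $I$ of its $(n-1)$-simplices $F_I$. For $i\in I\in\T$, exactly one other simplex contains the face of $F_I$ opposite to $v_i$. We denote its index set by
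$$I^i=(I\setminus\{i\})\cup\{l(i)\},\qquad l(i)\notin I.$$

Positive weights $w_I$ with sum $1$ make $I$ a random element of $\T$. We write $\chi_j=\chi_j(I)$ for the indicator of $j\in I$, and put
$$p_j=\sum_Iw_I\chi_j(I),\qquad q_j=1-p_j.$$
Then $0<p_j<1$, $\sum_jp_j=n$ and $\sum_jq_j=k$.

The extremal configurations will be recognized from their linear relations.

\begin{lemma}\label{recog}
Let the unit vectors $v_1,\ldots,v_N$ satisfy $\sum_jv_j\otimes v_j=\frac Nn\Id$, and let $W=\{y\in\R^N:\sum_jy_jv_j=0\}$. Assume one of the following.
\begin{description}
\item{\rm(a)} $W$ is the space of vectors that are constant on each block of some partition of $\{1,\ldots,N\}$.
\item{\rm(b)} There is an $n$-element set $I$ such that every $i\in I$ has some $l(i)\notin I$ with $y_i=y_{l(i)}$ for all $y\in W$.
\end{description}
Then $k$ divides $n$, and ${\rm conv}\{v_1,\ldots,v_N\}$ is congruent to $Q_{n,k}$.
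\end{lemma}
\proof Under (b), the vectors of $W$ are constant on the $k$ blocks $\{l\}\cup\{i:l(i)=l\}$, $l\notin I$. As $\dim W=k$, (a) follows.

The Gram matrix of the $v_j$ is $N/n$ times the orthogonal projection onto $W^\perp$. Under (a), its entries are $\frac Nn(\delta_{ij}-1/|B|)$ within a block $B$, and zero between blocks. The diagonal entries equal $1$, so $|B|=N/k$. This is the Gram matrix of the vertices of $Q_{n,k}$. \proofbox

We now outline the paper. Section~\ref{secvol} expresses the volume through a Gaussian integral over the space of linear relations, which proves Theorem~\ref{vol}. Section~\ref{secsurf} puts the outer normals in isotropic position and proves Theorem~\ref{surf}. Section~\ref{seccirc} derives Theorem~\ref{circ} from the Brascamp--Lieb inequality. Section~\ref{secanalytic} provides a stability estimate for the Gaussian integral, which is used in Sections~\ref{secfew} and~\ref{secstab}.

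\section{An identity for the volume: proof of Theorem~\ref{vol}}\label{secvol}

Let $\varphi$ be the standard Gaussian density, and put
$$\Psi(t)=\int_t^\infty\varphi(s)\,ds,\qquad\psi=\log(\varphi/\Psi).$$
The derivative $\psi'(t)=\varphi(t)/\Psi(t)-t$ satisfies $0<\psi'(t)\le1+|t|$.

Suppose that $Q$ has vertices $v_1,\ldots,v_N$ and $0\in{\rm int}\,Q$. We use the cone-volume weights
$$w_I=\frac{d_I}{n!\,V(Q)},\qquad d_I=|\det(v_i)_{i\in I}|.$$
Define
$$M=\sum_jp_jv_j\otimes v_j,\qquad W=\Bigl\{y\in\R^N:\sum_j\sqrt{p_j}\,y_jv_j=0\Bigr\},$$
and, for $y\in W$,
\begin{equation}\label{Delta}
\Delta_I(y)=\sum_j(p_j-\chi_j(I))\left(\psi\Bigl(\frac{y_j}{\sqrt{q_j}}\Bigr)+\frac12\log\frac{q_j}{p_j}\right).
\end{equation}
Let $\E_y$ denote expectation for the standard Gaussian measure on $W$, and put $\Theta=\sum_Iw_I\E_ye^{\Delta_I}$. Since $\sum_Iw_I\Delta_I=0$,
\begin{equation}\label{Theta}
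\Theta-1=\sum_Iw_I\,\E_y\bigl(e^{\Delta_I}-1-\Delta_I\bigr)\ge0.
\end{equation}

The following proof splits a random vector according to the optimal basis of a linear program, as in M.~Dyer, A.~Frieze and C.~McDiarmid \cite{DFM}. Comparing arithmetic and geometric means over bases follows Barthe's proof of Ball's determinant inequality \cite{Bar98}. We choose the distributions so that the geometric mean is exactly Gaussian.

\begin{prop}\label{identity}
With this notation,
$$n!\,V(Q)\,\Theta=\sqrt{\det M}\,\exp\Bigl(\frac12\sum_jH(p_j)\Bigr).$$
\end{prop}
\proof Consider the tail functions $G_j(t)=\Psi(t/\sqrt{q_j})^{q_j}$. The corresponding probability densities are
$$f_j(t)=-G_j'(t)=\sqrt{q_j}\,e^{\psi(t/\sqrt{q_j})}G_j(t).$$
Because $p_j+q_j=1$, they satisfy
\begin{equation}\label{gauss}
G_j(t)^{p_j}f_j(t)^{q_j}=q_j^{q_j/2}\varphi(t/\sqrt{q_j})^{q_j}=\left(\frac{q_j}{2\pi}\right)^{q_j/2}e^{-t^2/2}.
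\end{equation}

The map $A:\R^N\to\R^n$ given by $At=\sum_j\sqrt{p_j}\,t_jv_j$ has kernel $W$, and $AA^\top=M$. The cones over the simplices $F_I$ tile $\R^n$. Hence their preimages $W+\R_+^I$ tile $\R^N$.

The Jacobian of the addition map $W\times\R^I\to\R^N$ is that of the orthogonal projection $\R^I\to W^\perp$. It therefore equals $d_I\prod_{j\in I}\sqrt{p_j}/\sqrt{\det M}$. We integrate the density $\prod_jf_j(t_j)$ over each tile, first in the variables of $\R_+^I$, and obtain
$$1=\frac{n!\,V(Q)}{\sqrt{\det M}}\int_W\sum_Iw_I\prod_{j\in I}\sqrt{p_j}\,G_j(y_j)\prod_{j\notin I}f_j(y_j)\,dy.$$
By (\ref{Delta}) and (\ref{gauss}), the product belonging to $I$ equals
$$e^{\Delta_I(y)}\prod_j\bigl(\sqrt{p_j}\,G_j(y_j)\bigr)^{p_j}f_j(y_j)^{q_j}=e^{\Delta_I(y)}\,e^{-\frac12\sum_jH(p_j)}\,(2\pi)^{-k/2}e^{-\|y\|^2/2}.$$
As $\dim W=k$, the identity follows. \proofbox

\noindent{\bf Proof of Theorem~\ref{vol}: } By (\ref{mono}), we may assume that $Q$ has exactly $N$ vertices. Move the origin to the centroid of $Q$, so that $Q\subset z+B^n$ for some $z$. The cone over $F_I$ has centroid $\frac1{n+1}\sum_{j\in I}v_j$. Therefore $\sum_jp_jv_j=0$, and
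\begin{equation}\label{trace}
\tr M=\sum_jp_j\|v_j-z\|^2-n\|z\|^2\le n.
\end{equation}
Thus $\det M\le1$. Concavity gives $\sum_jH(p_j)\le NH(k/N)$. Together with $\Theta\ge1$, Proposition~\ref{identity} yields $n!\,V(Q)\le\beta(n,k)$.

In the case of equality, we have $z=0$, $\|v_j\|=1$, $M=\Id$, $p_j=n/N$ and $\Theta=1$. By (\ref{Theta}), every $\Delta_I$ vanishes on $W$. Fix $I\in\T$. For $i\in I$ and $y\in W$,
$$0=\Delta_I(y)-\Delta_{I^i}(y)=\psi\bigl(y_{l(i)}\sqrt{N/k}\bigr)-\psi\bigl(y_i\sqrt{N/k}\bigr).$$
Since $\psi$ is strictly increasing, $y_i=y_{l(i)}$. Now Lemma~\ref{recog}(b) applies. \proofbox

\section{Surface area and radii: proof of Theorem~\ref{surf}}\label{secsurf}

Let $Q$ have vertices $v_1,\ldots,v_N$; the origin is arbitrary. In this section $w_I$ is the area of $F_I$ divided by $S(Q)$, and $\E$ is the average over $I$. Let $\nu=\nu_I$ be the outer unit normal of $F_I$, and put $h=nV(Q)/S(Q)$. The centroid of $F_I$ is $\frac1n\sum_j\chi_jv_j$, so the divergence theorem gives
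$$\E\nu=0,\qquad\sum_j\E[\chi_j\nu]\otimes v_j=h\,\Id.$$

The matrix $C=\E[\nu\otimes\nu]$ is positive definite with trace $1$. Hence $\tr C^{-1/2}\ge n^{3/2}$, with equality only if $C=\Id/n$. The random vector $\xi=C^{-1/2}\nu$ is centred and isotropic, and
\begin{equation}\label{div}
\sum_j\E[(\chi_j-p_j)\xi]\otimes v_j=h\,C^{-1/2}.
\end{equation}
The variables $\zeta_j=\langle v_j,\xi\rangle$ satisfy $\E\zeta_j^2=\|v_j\|^2$ and $\E[\zeta_j\xi]=v_j$. Taking traces in (\ref{div}) and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{key}
n^{3/2}h\le h\,\tr C^{-1/2}=\sum_j\E[(\chi_j-p_j)\zeta_j]\le\sum_j\sqrt{p_jq_j}\,\|v_j\|.
\end{equation}

\noindent{\bf Proof of Theorem~\ref{surf}: } We may assume that $Q$ has exactly $N$ vertices and circumscribed ball $B^n$. Since $\sum_j\sqrt{p_jq_j}\le\sqrt{nk}$, (\ref{key}) gives $h\le\sqrt k/n$, as required.

Equality forces $\|v_j\|=1$, $p_j=n/N$, $C=\Id/n$ and $\zeta_j=(\chi_j-p_j)/\sqrt{p_jq_j}$. Then (\ref{div}) shows that $\sum_jv_j\otimes v_j$ is a multiple of $\Id$, and hence equals $\frac Nn\Id$. For $i\in I\in\T$, we have
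$$\langle v_j,\xi_I-\xi_{I^i}\rangle=\frac N{\sqrt{nk}}\,(\delta_{ji}-\delta_{j,l(i)}).$$
Thus every relation $\sum_jy_jv_j=0$ satisfies $y_i=y_{l(i)}$, and Lemma~\ref{recog}(b) applies. \proofbox

\noindent{\bf Proof of Corollary~\ref{radii}: } We always have $h\ge r(Q)$, which proves (i) for vertices.

Now let $P$ have at most $N$ facets and inscribed ball $B^n$, and suppose that $P\subset z+RB^n$. The polar $Q=P^\circ\subset B^n$ has at most $N$ vertices. If $h_I$ is the distance of the hyperplane of $F_I$ from the origin, then $x_I=\nu_I/h_I$ is a vertex of $P$. The weights $w_I'=w_Ih_I/h$ sum to $1$, and $\sum_Iw_I'x_I=0$. Therefore
$$\frac n{\sqrt k}\le\frac1h=\sum_Iw_I'\|x_I\|\le\Bigl(\sum_Iw_I'\|x_I-z\|^2\Bigr)^{1/2}\le R.$$
Equality implies equality in Theorem~\ref{surf}, with circumscribed ball $B^n$. This completes (i).

Caps of radius $\alpha<\pi/2$ cover the sphere exactly when the convex hull of their centres contains $(\cos\alpha)B^n$. So (ii) follows from (i).

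In (iii), we have $h\ge1$ and $\sqrt{p_jq_j}\le1/2$, so (\ref{key}) gives the inequality. Equality forces $p_j=1/2$, and hence $N=2n$. It also forces $C=\Id/n$, $\zeta_j=\|v_j\|(2\chi_j-1)$ and $h=1$. The last condition means that every facet touches $B^n$. Taking $I\ni j$, we get $\|v_j\|=\zeta_j(I)=\sqrt n$, and the equality case of (i) applies. \proofbox

\section{Circumscribed polytopes: proof of Theorem~\ref{circ}}\label{seccirc}

We use the geometric Brascamp--Lieb inequality \cite{Ball91,Bar98}. If unit vectors $b_j$ in a Euclidean space $W$ and numbers $c_j>0$ satisfy $\sum_jc_jb_j\otimes b_j=\Id_W$, then
\begin{equation}\label{BLineq}
\int_W\prod_jf_j(\langle z,b_j\rangle)^{c_j}\,dz\le\prod_j\Bigl(\int_\R f_j\Bigr)^{c_j}
\end{equation}
for all integrable functions $f_j\ge0$.

Let $u_1,\ldots,u_N$ be the atoms of $\mu$, and put $m=N/k$. The space $W=\{y:\sum_jy_ju_j=0\}$ contains ${\bf 1}=(1,\ldots,1)$. By isotropy, the projections $\pi_j$ of the standard basis vectors onto $W$ satisfy $\|\pi_j\|^2=1-n/N=1/m$.

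The map $x\mapsto(1-\langle x,u_j\rangle)_j$ is a similarity of ratio $\sqrt{N/n}$ from the interior of $Z(\mu)$ onto
$$K=\{g\in(0,\infty)^N:g-{\bf 1}\in W^\perp\}.$$
Writing $|K|$ for its $n$-dimensional volume, we have
\begin{equation}\label{KZ}
|K|=(N/n)^{n/2}V(Z(\mu)).
\end{equation}

The map $(g,y)\mapsto(g_je^{y_j})_j$ is a bijection from $K\times W$ onto $(0,\infty)^N$. This is a form of Birch's theorem \cite{Bir}: the component $y$ belonging to a point $t$ is the unique critical point on $W$ of the strictly convex, coercive function $\sum_j(t_je^{-y_j}+y_j)$. The Jacobian of the map is $e^{\sum_jy_j}\det A$, where
$$A=A(g)=\sum_jg_j\pi_j\otimes\pi_j$$
acts on $W$. On $K\times W$ we have $\sum_jy_j=\sum_jg_jy_j$ and $\sum_jg_j=N$. Integrating $e^{-\sum_jt_j}$ over the orthant therefore gives
\begin{equation}\label{Lambda}
1=\int_K\Lambda(g)\,dg,\qquad\Lambda(g)=e^{-N}\det A\int_W\exp\Bigl(\sum_jg_j(y_j-e^{y_j}+1)\Bigr)dy.
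\end{equation}

Fix $g\in K$. Write $A^{-1/2}\pi_j=b_j/\sqrt{m_j}$ with $\|b_j\|=1$, and put $c_j=g_j/m_j$. Then
$$\sum_jc_jb_j\otimes b_j=\Id_W,\qquad\sum_jc_j=k,\qquad\sum_jc_jm_j=N,\qquad\langle b_j,Ab_j\rangle=\frac{m_j}m.$$
Substitute $y=A^{-1/2}z$ in (\ref{Lambda}), and apply (\ref{BLineq}) with
$$f_j(t)=\exp\bigl(m_j(t/\sqrt{m_j}-e^{t/\sqrt{m_j}}+1)\bigr).$$
If $L(t)=\log\Gamma(t)+t-(t-1)\log t$, then $\int f_j=e^{L(m_j)}/\sqrt{m_j}$. Hence
$$\log\Lambda(g)\le-N+\frac12\log\det A+\sum_jc_j\Bigl(L(m_j)-\frac12\log m_j\Bigr).$$
Concavity of the logarithm gives
$$\log\det A=\sum_jc_j\langle b_j,(\log A)b_j\rangle\le\sum_jc_j\log(m_j/m).$$
The function $L$ is strictly concave, because
$$L''(t)=\sum_{i\ge1}\frac1{(t+i)^2}-\frac1t<0.$$
Thus $\sum_jc_jL(m_j)\le kL(m)$, and we obtain
$$\Lambda(g)\le\Gamma(m)^k\,m^{-N+k/2}.$$
The asserted inequality follows from (\ref{KZ}) and (\ref{Lambda}).

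In the case of equality, for almost every $g$ we have $m_j=m$ for all $j$ and $\det A=1$. Since $\tr A=\sum_jg_j/m=k$, this means that $A(g)=\Id_W$. Hence $\sum_jt_jy_jy_j'=0$ whenever $t\in W^\perp$ and $y,y'\in W$. So $W$ is closed under coordinatewise products and contains ${\bf 1}$. Such a subspace satisfies condition (a) of Lemma~\ref{recog}, which finishes the proof. \proofbox

\section{An analytic stability estimate}\label{secanalytic}

We use standard facts about Hermite expansions; see \cite{Jan}. Let ${\rm He}_d$ be the Hermite polynomial of degree $d$, normalized in $L^2$ of the Gaussian measure. If $g,g'$ are jointly standard Gaussian with correlation $\rho$, then $\E\,{\rm He}_d(g){\rm He}_d(g')=\rho^d$. A polynomial $Y$ of degree $d$ in Gaussian variables satisfies $\|Y\|_4\le3^{d/2}\|Y\|_2$.

As $t\to\infty$, we have $\psi(t)+\psi(-t)=-t^2/2+\log t+O(1)$. The even part of $\psi$ is therefore not a polynomial. Fix once and for all an even $d\ge4$ for which the coefficient $\alpha_d$ of ${\rm He}_d$ in $\psi$ is nonzero.

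\begin{lemma}\label{chaos}
Let $b_j$ be unit vectors in a Euclidean space $W$, let $\rho_{ij}=\langle b_i,b_j\rangle$, and let $y$ be standard Gaussian in $W$. Suppose that a function $X$ of $y$ satisfies
$$\|X\|_4\le\ell,\qquad\Bigl\|X-t_0-\sum_jt_j\psi(\langle y,b_j\rangle)\Bigr\|_2\le\eta,$$
where $\ell\ge1$ and the $t_j$ are real. Then
$$\sum_{i,j\ge1}t_it_j\rho_{ij}^d=O\bigl(\eta^2+\ell^2\,\E_y(e^X-1-X)\bigr).$$
\end{lemma}
\proof The projection of $t_0+\sum_jt_j\psi(\langle y,b_j\rangle)$ onto the $d$th Hermite space is $Y=\alpha_d\sum_jt_j{\rm He}_d(\langle y,b_j\rangle)$, and $\|Y\|_2^2=\alpha_d^2\sum_{i,j}t_it_j\rho_{ij}^d$. Put
$$\sigma=\E_y\min\{X^2,1\}\le e\,\E_y(e^X-1-X).$$
Separating the events $|X|\le1$ and $|X|>1$, we find
$$\|Y\|_2^2\le\eta\|Y\|_2+\E_y|XY|\le(\eta+\sqrt\sigma)\|Y\|_2+\sqrt\sigma\,\ell\,\|Y\|_4.$$
Now use $\|Y\|_4\le3^{d/2}\|Y\|_2$. \proofbox

\section{Proof of Theorem~\ref{few}}\label{secfew}

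Let $Q$ be a maximizer, and let $n/k^6$ be sufficiently large. By (\ref{model}) and Taylor's formula,
$$\eps:=\log\beta(n,k)-\log(n!\,V(Q))=O(k^3/n^2).$$
By Theorem~\ref{vol} and (\ref{mono}), $Q$ has exactly $N$ vertices. We use the notation of Section~\ref{secvol}.

\medskip\noindent{\it Isotropy.} We first derive the Lagrange conditions; compare \cite{BeH,HL}. Perturb the vertices slightly, keeping $\T$ fixed, and let $U$ be the volume enclosed by the resulting triangulated surface. It is a polynomial in the vertices, and it is at most the volume of their convex hull. So $U$ has a local maximum at $(v_j)$ subject to $\|v_j\|\le1$.

Its behaviour under translations and linear maps gives
$$\sum_j\nabla_jU=0,\qquad\sum_j\nabla_jU\otimes v_j=V(Q)\,\Id.$$
For $o\in{\rm int}\,Q$, the number $\langle\nabla_jU,v_j-o\rangle$ is the total volume of the cones with apex $o$ over the simplices containing $v_j$. In particular $\nabla_jU\ne0$. Thus $\|v_j\|=1$ and $\nabla_jU=\kappa_jv_j$ with $\kappa_j>0$. It follows that $0\in{\rm int}\,Q$, and taking $o=0$ gives $\kappa_j=p_jV(Q)$. Therefore
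$$\sum_jp_jv_j=0,\qquad M=\Id.$$
The orthogonal projection $\Pi$ onto $W$ thus has entries $\delta_{ij}-\sqrt{p_ip_j}\langle v_i,v_j\rangle$. Write its columns as $\sqrt{q_j}\,b_j$, where $\|b_j\|=1$, and put $\rho_{ij}=\langle b_i,b_j\rangle$. Then
\begin{equation}\label{dualiso}
\sum_jq_j\rho_{ij}^2=1\quad\mbox{for all }i.
\end{equation}

\noindent{\it The correlations are nearly integers.} With $q=k/N$, Proposition~\ref{identity} reads
$$\log\Theta+\frac12\sum_j\bigl(H(q)+H'(q)(q_j-q)-H(q_j)\bigr)=\eps.$$
Since $-H''(t)\ge1/t$, the $j$th summand is at least $(q_j-q)^2/(2\max\{q,q_j\})$. As $\eps/q$ is small, we get $q/2\le q_j\le2q$, and also $\Theta-1=O(\eps)$.

Next, $\sum_j(p_j-\chi_j)=0$ and $\sum_j|p_j-\chi_j|\le2k$. So (\ref{Delta}) has the form $t_0+\sum_j(p_j-\chi_j)\psi(\langle y,b_j\rangle)$ with $t_0=O(k)$, and $\|\Delta_I\|_4=O(k)$. Apply Lemma~\ref{chaos} with $\eta=0$ and average over $I$. Since $d\ge4$ is even,
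$$\sum_Iw_I\sum_{i,j}(p_i-\chi_i)(p_j-\chi_j)\rho_{ij}^d=\sum_{i,j}\bigl({\rm Prob}(i,j\notin I)-q_iq_j\bigr)\rho_{ij}^d\ge k-\sum_{i,j}q_iq_j\rho_{ij}^4.$$
Using (\ref{Theta}) and (\ref{dualiso}), we conclude that
\begin{equation}\label{nearint}
\sum_{i,j}q_iq_j\rho_{ij}^2(1-\rho_{ij}^2)=O\bigl(k^2(\Theta-1)\bigr).
\end{equation}
Consequently $\sum_jq_j\rho_{ij}^2(1-\rho_{ij}^2)\le\delta^2$ for every $i$, where $\delta=O(k^2/\sqrt n)$. Our hypothesis makes $k\delta$ as small as we wish.

Given $i$ and $i'$, average over $j$ with the probability weights $q_j\rho_{ij}^2$. This produces an index $j$ with
$$(1-\rho_{ij}^2)+\rho_{i'j}^2(1-\rho_{i'j}^2)\le2\delta^2.$$
So $b_i$ is within $2\delta$ of $\pm b_j$, and $\rho_{ii'}$ is within $O(\delta)$ of $0$, $1$ or $-1$. In particular, $\rho_{ij}>1/2$ defines an equivalence relation. By (\ref{dualiso}), each class $B$ has $\sum_{j\in B}q_j\le1+O(\delta)$.

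\medskip\noindent{\it The classes have mass one.} Fix $I\in\T$. Let $\langle\cdot,x\rangle=1$ be the hyperplane of $F_I$, and put $\gamma_j=1-\langle v_j,x\rangle\ge0$. Then $\gamma_j=0$ for $j\in I$, and $\sum_jp_j\gamma_j=n$. The vector $(\sqrt{p_j})_j$ lies in $W$, and it is the projection of $(\sqrt{p_j}\gamma_j)_j$ onto $W$. Comparing $i$th coordinates gives
$$1=\sum_{j\notin I}p_j\gamma_j\sqrt{\frac{q_iq_j}{p_ip_j}}\,\rho_{ij}\le O(k)\max_{j\notin I}\rho_{ij}.$$
Since $k\delta$ is small, some $j\notin I$ is equivalent to $i$.

Every class therefore meets the complement of every $I\in\T$, which implies $\sum_{j\in B}q_j\ge1$. The total mass is $k$, and each class has mass at most $1+O(\delta)$. Hence there are exactly $k$ classes, each of mass $1$. By the concavity of $H$ and $\phi$,
$$\sum_jH(q_j)\le\sum_B\phi(|B|)\le\sum_{a=1}^k\phi(N_a).$$
Proposition~\ref{identity} and (\ref{model}) give $V(Q)\Theta\le V(Q_{n,k})$.

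Maximality now forces $\Theta=1$, class sizes $N_1,\ldots,N_k$, and $q_j=1/|B|$ on each class $B$. By (\ref{nearint}), all $\rho_{ij}$ lie in $\{0,\pm1\}$. The $b_j$ take $k$ values and span $W$, so these values are orthonormal. The formula for $\Pi$ shows that $\langle v_i,v_j\rangle=-1/(|B|-1)$ for distinct $i,j\in B$, and that it vanishes between classes. Thus $Q$ is congruent to $Q_{n,k}$. \proofbox

\section{Proof of Theorem~\ref{stab}}\label{secstab}

We may assume that $n^3\sqrt\eps$ is less than a small absolute constant. Theorems~\ref{vol} and~\ref{surf}, with (\ref{mono}), then show that $Q$ has exactly $2n$ vertices. Put $s_j=2\chi_j-1$. Under either hypothesis, we shall verify the assumptions of the following lemma.

\begin{lemma}\label{basis}
Let $\|v_j\|\le2$ for $j=1,\ldots,2n$. Suppose that $f_1,\ldots,f_n\in\R^n$ satisfy
$$|\langle f_i,f_{i'}\rangle-\delta_{ii'}|\le\eta,\qquad|\langle v_j,f_i\rangle-\delta_{ji}+\delta_{j,n+i}|\le\eta$$
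for all indices. Then there is an orthonormal basis $u_1,\ldots,u_n$ with $\|v_i-u_i\|\le3n\eta$ and $\|v_{n+i}+u_i\|\le3n\eta$ for all $i$.
\end{lemma}
\proof Let $F$ be the matrix with columns $f_i$, and let $U$ be the orthogonal factor in its polar decomposition. Then $\|F-U\|\le\|F^\top F-\Id\|\le n\eta$. Each $F^\top v_j$ is within $\sqrt n\,\eta$ of the corresponding signed coordinate vector. Take for $u_i$ the columns of $U$. \proofbox

\noindent{\it The hypothesis on the volume.} Place the origin as in the proof of Theorem~\ref{vol}. Proposition~\ref{identity} shows that the three nonnegative quantities
$$\Theta-1,\qquad-\log\det M,\qquad\sum_j(\log2-H(p_j))$$
are $O(\eps)$. Together with (\ref{trace}), this gives
$$p_j=\tfrac12+O(\sqrt\eps),\qquad\|M-\Id\|=O(\sqrt\eps),\qquad\|z\|=O(\sqrt\eps),\qquad\|v_j\|=1+O(\sqrt\eps).$$

The projection onto $W$ has entries $\Pi_{ij}=\delta_{ij}-\sqrt{p_ip_j}\langle v_i,M^{-1}v_j\rangle$. Write its columns as $\sqrt{\Pi_{jj}}\,b_j$, and put $\rho_{ij}=\langle b_i,b_j\rangle$. Then
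\begin{equation}\label{rhov}
\Pi_{jj}=\tfrac12+O(\sqrt\eps),\qquad\rho_{ij}=2\delta_{ij}-\langle v_i,v_j\rangle+O(\sqrt\eps).
\end{equation}
Since $\sum_j\Pi_{jj}b_j\otimes b_j=\Id_W$, the operator $\sum_jb_j\otimes b_j$ has $n$ eigenvalues of the form $2+O(\sqrt\eps)$. Their sum is exactly $2n$. Summing their squares, we obtain
$$\sum_{i\ne j}\rho_{ij}^2=2n+O(n\eps).$$

By (\ref{Theta}), some $I$ has $\E_y(e^{\Delta_I}-1-\Delta_I)=O(\eps)$. From (\ref{Delta}), (\ref{rhov}) and the bound on $\psi'$,
$$\|\Delta_I\|_4=O(n),\qquad\Bigl\|\Delta_I+\frac12\sum_js_j\psi(\langle y,b_j\rangle)\Bigr\|_2=O(n\sqrt\eps).$$
Lemma~\ref{chaos} gives $2n-\sum_{i\ne j}\rho_{ij}^4=O(n^2\eps)$, as an upper bound. Consequently
$$\sum_{i\ne j}\rho_{ij}^2(1-\rho_{ij}^2)=O(n^2\eps).$$
Thus $\langle v_i,v_j\rangle=a_{ij}+O(n\sqrt\eps)$ for a symmetric matrix with entries $a_{ij}\in\{0,\pm1\}$ and $a_{ii}=1$.

The relations
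$$\sum_jp_j\langle v_i,v_j\rangle=0,\qquad\sum_jp_j\langle v_i,v_j\rangle^2=\langle v_i,Mv_i\rangle$$
force the integers $\sum_ja_{ij}$ and $\sum_ja_{ij}^2$ to equal $0$ and $2$, respectively. So each row has exactly one nonzero entry off the diagonal, and this entry is $-1$. After relabelling, Lemma~\ref{basis} applies with $f_i=v_i$ and $\eta=O(n\sqrt\eps)$. Since $\|z\|=O(\sqrt\eps)$, the assertion follows.

\medskip\noindent{\it The hypothesis on the surface area.} We use the notation of Section~\ref{secsurf}, so that $(1-\eps)/\sqrt n\le h\le1/\sqrt n$. Put $D_I=\sum_j(s_j(I)-\zeta_j(I))^2$. By (\ref{key}),
\begin{equation}\label{ED}
0\le\E D_I\le4n-4h\,\tr C^{-1/2}\le4n\eps.
\end{equation}
In particular, $\tr(nC)^{-1/2}\le n/(1-\eps)$. Since $\tr(nC)=n$, the eigenvalues $\lambda_i$ of $nC$ satisfy
$$\sum_i\Bigl(\lambda_i^{-1/2}+\frac{\lambda_i}2-\frac32\Bigr)=O(n\eps),$$
and hence $\lambda_i=1+O(\sqrt{n\eps})$. Equation (\ref{div}) gives
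$$\sum_jv_j\otimes v_j-2hC^{-1/2}=\sum_j\E[(\zeta_j-s_j)\xi]\otimes v_j.$$
The right-hand side has norm at most $\sum_j\|\zeta_j-s_j\|_2=O(n\sqrt\eps)$. Therefore
\begin{equation}\label{frame}
\Bigl\|\sum_jv_j\otimes v_j-2\,\Id\Bigr\|=O(n\sqrt\eps),\qquad\|\xi-\sqrt n\,\nu\|=O(n\sqrt\eps).
\end{equation}

Call $I$ good if $D_I\le8n\eps$. By (\ref{ED}), the good sets have total weight at least $1/2$. If $I$ is good and $i\in I$, then (\ref{frame}) gives $\langle v_i-v_{l(i)},\nu_I\rangle\ge1/\sqrt n$. Over their common face, $F_{I^i}$ thus has height at least $1/\sqrt n$, while $F_I$ has height at most $2$. It follows that $w_I\le2\sqrt n\,w_{I^i}$. Each simplex has $n$ neighbours, so
$$\sum_{I\ {\rm good}}w_I\sum_{i\in I}D_{I^i}\le2n^{3/2}\,\E D_I\le8n^{5/2}\eps.$$
Choose a good $I$ with $\sum_{i\in I}D_{I^i}\le16n^{5/2}\eps$. Put $\eta=n^{5/4}\sqrt\eps$, and let $f_i=(\xi_I-\xi_{I^i})/2$ for $i\in I$.

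The vector $(\langle v_j,f_i\rangle)_j$ is within Euclidean distance $O(\eta)$ of $(\delta_{ji}-\delta_{j,l(i)})_j$. Hence (\ref{frame}) yields
$$2\langle f_i,f_{i'}\rangle=\delta_{ii'}+\delta_{l(i),l(i')}+O(\eta).$$
Suppose that $l(i)=l(i')=l$ for distinct $i,i'$. Then $\|f_i+f_{i'}\|^2=3+O(\eta)$ and $\langle v_l,f_i+f_{i'}\rangle=-2+O(\eta)$, which contradicts $\|v_l\|\le1$. So $i\mapsto l(i)$ is a bijection from $I$ onto its complement. Lemma~\ref{basis} gives Hausdorff distance $O(n^{9/4}\sqrt\eps)$, and the proof is complete. \proofbox

\end{document}
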